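\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\A{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\cO{\mathcal{O}}
\def\cL{\mathcal{L}}
\def\m{\mathfrak{m}}
\def\Kb{\overline{K}}
\def\Fb{\overline{\F}}
\def\tY{\widetilde{Y}}
\def\Spec{\operatorname{Spec}}
\def\Sw{\operatorname{Sw}}
\def\Ker{\operatorname{Ker}}
\def\length{\operatorname{length}}

\title{Good reduction of regular models with isolated singularities}
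\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A theorem of A'Campo implies that an isolated critical point of a holomorphic function has unipotent monodromy only if it is an ordinary double point of odd dimension. We prove the same statement for regular schemes over the integers of a local field of odd residue characteristic. No tame resolution is assumed, and the residue characteristic may be small compared with the dimension and the Milnor number. As a consequence, a proper regular model of even relative dimension with isolated singularities is smooth if and only if its middle cohomology is unramified. We obtain the same criterion of N\'eron--Ogg--Shafarevich type for all regular complete intersections of dimension at least two, other than odd-dimensional quadrics. For Calabi--Yau varieties of odd dimension, we prove a version involving Frobenius weights by estimating a $p$-adic period at a node.
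\end{abstract}

\maketitle

\section*{Introduction}

The reduction of a variety over a local field is reflected in the Galois action on its cohomology. Precise criteria are known for abelian varieties \cite{ST}, for curves \cite{DM}, \cite{Sa1}, and, under a semistable reduction hypothesis, for $K3$ surfaces \cite{LM}, \cite{CLL}. In general, unramified cohomology does not guarantee that a smooth model exists. This fails already for Calabi--Yau threefolds \cite{CvS}, \cite{CO}. Here we start instead from a given model. Let $K$ be a nonarchimedean local field, with ring of integers $\cO$, residue characteristic $p$ and inertia group $I$, and fix a prime $\ell\neq p$. For a proper regular $\cO$-scheme $X$ whose special fiber has isolated singularities, we ask: (1) If $I$ acts trivially on the $\ell$-adic cohomology of the generic fiber, must $X$ be smooth? (2) Which singularities can occur if $I$ acts unipotently?

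We use the following terminology.

\begin{definition}\label{defmodel}
A \textsl{regular model with isolated singularities} is a regular scheme $X$, flat and of finite type over $\cO$ of pure relative dimension $n\ge 1$, which is smooth over $\cO$ outside a finite subset of the special fiber $Y$. For a singular point $x$ of $Y$, we write $\Phi_x$ for the space of $\ell$-adic vanishing cycles at $x$ in degree $n$. It is a representation of $I$.
\end{definition}

For curves, Question (2) belongs to the theory of semistable reduction, and the answer is that only nodes occur \cite{DM}, \cite{Sa1}. Over the complex numbers, it is answered in all dimensions by the following result of A'Campo \cite{AC}.

\begin{theorem}\label{acampo}
Let $f\colon(\C^{n+1},0)\to(\C,0)$ have an isolated critical point. Then the monodromy of $f$ has Lefschetz number zero. In particular, if the monodromy is unipotent, then $n$ is odd and the critical point is nondegenerate.
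\end{theorem}

The first assertion is false in residue characteristic $p$. For the regular model $uv+z^p=p$ over $\Z_p$, the space $\Phi_x$ is the reduced permutation representation on the roots of $z^p-p$, and every element of $I$ which moves the $p$-th roots of unity has Lefschetz number $1$. Resolution of singularities would not remove the difficulty. In the arithmetic A'Campo formula for a normal crossings model \cite{Ni}, all components whose multiplicity is a power of $p$ contribute to the trace. In higher dimensions, the inertia action is known for ordinary double points \cite[XV]{SGA7}, and has been studied for rational double points of surfaces in \cite{Ko}. The Deligne--Milnor formula \cite[XVI]{SGA7}, \cite{BP} computes the sum of the dimension and the Swan conductor of $\Phi_x$, but does not decide whether the action is unipotent.

Our main result is that the second assertion of Theorem~\ref{acampo} nevertheless remains true.

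\begin{theorem}\label{mainlocal}
Suppose that $p$ is odd. Let $X$ be a regular model with isolated singularities, and let $x$ be a singular point of $Y$. Then $I$ acts unipotently on $\Phi_x$ $\iff$ $n$ is odd and $x$ is an ordinary double point of $Y$.
\end{theorem}

For odd $p$, this answers Question (2), and also Question (1) in even dimensions.

\begin{corollary}\label{mainglobal}
Suppose that $p$ is odd, and let $X$ be a proper regular model with isolated singularities.
\begin{enumerate}
\item[\rm(i)] If $n$ is even, then $X$ is smooth over $\cO$ $\iff$ $H^n(X_{\Kb};\Q_\ell)$ is unramified $\iff$ $I$ acts unipotently on $H^n(X_{\Kb};\Q_\ell)$.
\item[\rm(ii)] If $n$ is odd, then $I$ acts unipotently on $H^n(X_{\Kb};\Q_\ell)$ $\iff$ every singular point of $Y$ is an ordinary double point.
\end{enumerate}
\end{corollary}

Both conditions in Definition~\ref{defmodel} are needed. Inertia acts unipotently for every semistable model, and it acts unipotently for every model after a sufficiently ramified base change.

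In odd dimensions, Question (1) is thus reduced to the case of nodes. The remaining issue is global, because the vanishing cycle of a node may be zero in cohomology, as it is for a quadric. For complete intersections this is the only exception, and the singularities of a regular model are automatically isolated.

\begin{theorem}\label{mainci}
Suppose that $p$ is odd. Let $X\subseteq\PP^N_{\cO}$ be a flat complete intersection of relative dimension $n\ge2$. Assume that $X$ is regular, and that $X_K$ is smooth and is not a quadric of odd dimension. Then $X$ is smooth over $\cO$ $\iff$ $H^n(X_{\Kb};\Q_\ell)$ is unramified.
\end{theorem}

For a smoothable complex nodal Calabi--Yau variety of dimension $2k+1$, Friedman \cite{Fr} ($k=1$) and Rollenske--Thomas \cite{RT} found a homological relation whose coefficients are the $k$-th powers of the smoothing parameters. It forces the vanishing cycles to be nonzero. We prove a $p$-adic form of this nonvanishing (Proposition~\ref{period}), which leads to the following criterion.

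\begin{theorem}\label{maincy}
Let $K$ be a finite extension of $\Q_p$ with ramification index $e$. Let $X$ be a projective regular model with isolated singularities, of relative dimension $n=2k+1\ge3$. Suppose that $\omega_{X/\cO}$ is globally generated (for example, trivial) and that $p>e+k$. Then $X$ is smooth over $\cO$ $\iff$ $H^n(X_{\Kb};\Q_\ell)$ is unramified and pure of weight $n$.
\end{theorem}

The purity condition is redundant if $Y$ has at most one singular point, or if the weight-monodromy conjecture holds for $X_K$. We do not know how to remove it in general. We also do not know whether Theorem~\ref{mainlocal} holds for $p=2$.

\medskip

As in L\^e's proof of Theorem~\ref{acampo} \cite{Le}, we compare the singularity with a hypersurface section $h=0$. We do not compute any trace. Instead, we consider the two-variable Alexander module of $h$ and a uniformizer, in the sense of \cite{Sab}, \cite{GL}. Its support is invariant under Frobenius, and is therefore a cone. This use of Frobenius goes back to Grothendieck's proof of the monodromy theorem \cite[Appendix]{ST}, and was applied to cohomology jump loci by Esnault--Kerz \cite{EK}. A cone meets the two coordinate axes with the same multiplicity, and this gives an identity between unipotent parts of nearby cycles in which no wild terms appear (Theorem~\ref{identity}). The identity reduces the problem to a function $f$ in characteristic $p$. It then shows that, if $f$ has unipotent monodromy, we can add squares of the coordinates to $f$ one at a time without changing the Milnor number.

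Section~\ref{s1} collects the results on vanishing cycles that we need. The identity is proved in \S\ref{ss2.1}, its first consequences are drawn in \S\ref{ss2.2}, and Theorem~\ref{mainlocal} is proved in \S\ref{ss2.3}. Corollary~\ref{mainglobal} and Theorems~\ref{mainci} and~\ref{maincy} are proved in \S\ref{ss3.1}, \S\ref{ss3.2} and \S\ref{ss3.3} respectively.

\section{Preliminaries}\label{s1}

\subsection{Milnor fibers}\label{ss1.1}
Let $\varpi$ be a uniformizer of $\cO$, let $\F$ be the residue field, with $q$ elements, and let $\Kb$ be a separable closure of $K$. A finite unramified extension of $K$ changes neither $I$ nor the regularity of a model, and we make such extensions freely. In particular, all singular points are taken to be rational. Cohomology is \'etale cohomology with coefficients in $\Q_\ell$ unless otherwise indicated.

Let $X$ be a flat $\cO$-scheme of finite type and relative dimension $n$, and let $x$ be a rational point of its special fiber. The \textsl{Milnor fiber} at $x$ is
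$$M(X)=\Spec\big(\cO^{\rm sh}_{X,x}\otimes_{\cO^{\rm sh}}\Kb\big).$$
Its cohomology is finite-dimensional \cite[Th.\ finitude, 3.2]{SGA45}. We write $\Phi(X)$ for its reduced cohomology in degree $n$. A function $g$ on an $\F$-variety with $g(x)=0$ defines, by base change, a scheme over $\F[[t]]$. We denote the corresponding objects by $M(g)$ and $\Phi(g)$. If $f$ is a function on a smooth variety with an isolated critical point at $x$, then $\mu(f)$ denotes the colength at $x$ of the ideal of partial derivatives of $f$.

We will use the following known results.

\begin{theorem}\label{standard}
\begin{enumerate}
\item[\rm(i)] If $X$ is a local complete intersection which is smooth over $\cO$ away from $x$, then the reduced cohomology of $M(X)$ is concentrated in degree $n$. The same holds with coefficients in $\Z/\ell^j$, and the resulting module is free \cite{Il1}.
\item[\rm(ii)] For an isolated critical point of a function $f$ on a smooth variety over an algebraically closed field, $\mu(f)=\dim\Phi(f)+\Sw\Phi(f)$ \cite[XVI, 2.4]{SGA7}.
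\item[\rm(iii)] If $p$ is odd, $g$ has an isolated critical point, $\Phi(g)$ is tame and $w$ is a new variable, then $\dim\Phi(g+w^2)=\dim\Phi(g)$. This is the tame case of the Thom--Sebastiani theorem \cite{Fu}, \cite{Il2}.
\item[\rm(iv)] Suppose that $p$ is odd, $X_K$ is smooth and $x$ is an ordinary double point of the special fiber. Then $X$ is \'etale locally defined by $Q=t$, with $Q$ a nondegenerate quadratic form over $\cO$ and $0\ne t\in\varpi\cO$. It is regular at $x$ $\iff$ $t$ is a uniformizer. The space $\Phi(X)$ has dimension one. If $n$ is odd, it is unramified of weight $n+1$. If $n$ is even, $I$ acts through the quadratic character attached to $\sqrt t$ \cite[XV]{SGA7}.
\end{enumerate}
\end{theorem}

We also use Gabber's absolute purity theorem \cite{Fuj}, in the form of the Gysin sequence for a regular divisor in a regular scheme.

\subsection{Unipotent parts}\label{ss1.2}
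Let $I'$ be the kernel of the character $I\to\Z_\ell(1)$ defined by the $\ell$-power roots of $\varpi$, and fix a generator $\tau$ of $\Z_\ell(1)$.

\begin{definition}
For an $\ell$-adic representation $V$ of $I$, let $V^u$ be the largest subrepresentation on which $I$ acts unipotently. Equivalently, $V^u$ is the generalized $1$-eigenspace of $\tau$ on $V^{I'}$. The functor $V\mapsto V^u$ is exact. If $M$ is a Milnor fiber or a similar scheme with an action of $I$, set
$$\chi^u(M)=\sum_i(-1)^i\dim H^i(M)^u.$$
\end{definition}

For a unit $g$ on a scheme $Z$ over $\cO^{\rm sh}$, the $\ell$-power roots of $g$ define a $\Z_\ell(1)$-torsor on $Z$. Let $\cL_j(g)$ be the associated local system with fiber $\Q_\ell[s]/(s^j)$, on which $\tau$ acts as multiplication by $e^s$. We write
$$H^i(Z;\cL(g))=\varprojlim_jH^i(Z;\cL_j(g)).$$
In all cases below, the groups in this limit are finite-dimensional. Passing to the limit therefore preserves exact sequences.

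\begin{lemma}\label{log}
Let $Z$ be an affine scheme over $\cO^{\rm sh}[1/\varpi]$ such that $\bigoplus_iH^i(Z_{\Kb};\Z/\ell)$ is finite. Then
$$\dim H^i(Z;\cL(\varpi))=\dim H^{i-1}(Z_{\Kb})^u.$$
\end{lemma}
\begin{proof}
Let $V^i=H^i(Z_{\Kb})^{I'}$. The order of $I'$ is prime to $\ell$, so the Hochschild--Serre sequence gives in the limit an exact sequence
$$V^{i-1}[[s]]\xrightarrow{e^s\tau-1}V^{i-1}[[s]]\to H^i(Z;\cL(\varpi))\to V^i[[s]]\xrightarrow{e^s\tau-1}V^i[[s]].$$
The determinant of $e^s\tau-1$ is $\prod(e^s\alpha-1)$, where $\alpha$ runs over the eigenvalues of $\tau$. This series is nonzero, and its order at $s=0$ is the multiplicity of the eigenvalue $1$.
\end{proof}

\subsection{Families over a base of dimension two}\label{ss1.3}
The next theorem is due to Deligne; see \cite[Proposition 6.1]{Or} and \cite[Proposition 2.8]{Sa2}. Subscripts in parentheses denote strict localizations.

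\begin{theorem}\label{generalbase}
Let $\varphi\colon P\to S$ be a morphism of finite type of noetherian $\Z[1/\ell]$-schemes, smooth outside a closed subscheme $Z$ which is quasi-finite over $S$. Let $\Lambda=\Z/\ell^j$. For a geometric point $x$ of $P$ with image $s$, let $\Psi_x$ be the derived direct image of $\Lambda$ under $P_{(x)}\to S_{(s)}$. Then $\Psi_x$ is constructible and commutes with base change. If $\xi,\eta$ are geometric points of $S_{(s)}$ and $\eta$ specializes to $\xi$, there is a natural distinguished triangle
$$\Psi_{x,\xi}\to\Psi_{x,\eta}\to\bigoplus_{z}\operatorname{Cone}(\Lambda\to\Psi_{z,\eta})\to,$$
where $z$ runs over the points of $Z_{(x)}$ above $\xi$.
\end{theorem}

In particular, the cohomology sheaves of $\Psi_x$ are locally constant outside the image of $Z_{(x)}$, which is closed. Hence:

\begin{corollary}\label{samerank}
Suppose moreover that $S$ is regular of dimension two. Let $D_1,D_2$ be regular curves through $s$ whose generic points are not in the image of $Z_{(x)}$. Then the Milnor fibers at $x$ of the restrictions of $\varphi$ over $D_1$ and over $D_2$ have the same Betti numbers. \qed
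\end{corollary}

The following form of Bertini's theorem will allow us to arrange this hypothesis.

\begin{lemma}\label{bertini}
Let $W$ be a reduced affine $\F$-scheme of finite type and pure dimension $m\ge1$, smooth away from $x$. After a finite extension of $\F$, the following hold.
\begin{enumerate}
\item[\rm(i)] There is a function $h\in\m_x\setminus\m_x^2$ whose zero scheme is smooth of dimension $m-1$ away from $x$.
\item[\rm(ii)] Suppose that $g(x)=0$ and that $dg$ does not vanish on $\{g=0\}\setminus\{x\}$. Then there is a unit $u$ at $x$ such that $ug$ has no critical points in a punctured neighborhood of $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Embed $W$ in an affine space with $x$ at the origin. Polynomials of degree at most $2$ vanishing at $x$ generate the $1$-jets at every point $y\neq x$. So the vanishing of $h(y)$ and $dh(y)$ imposes $m+1$ conditions on such an $h$, and (i) follows by counting dimensions. For (ii), let $u$ range over the polynomials of degree at most $1$. At a point $y$ with $g(y)\ne0$, the equation $d(ug)(y)=0$ imposes $m$ conditions on $u$. Thus, for general $u$, there are only finitely many such points. At points of $\{g=0\}$ we have $d(ug)=u\,dg$, which is nonzero on a punctured neighborhood of $x$.
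\end{proof}

\section{Local calculations}\label{s2}

\subsection{An identity for unipotent parts}\label{ss2.1}
The case $p=2$ is allowed in \S\ref{ss2.1} and \S\ref{ss2.2}.

\begin{assumption}\label{ass2}
The scheme $X$ is regular, flat and of finite type over $\cO$, of relative dimension $n$. Its special fiber $Y$ is smooth away from the rational point $x$. We do not require the generic fiber to be smooth.
\end{assumption}

\begin{theorem}\label{identity}
Under Assumption~\ref{ass2}, let $h\in\m_x\setminus\m_x^2$ be a function on $X$ such that $H=\{h=0\}$ is flat over $\cO$. Then
$$\chi^u(M(X))-\chi^u(M(H))=1-\chi^u(M(h|_Y)).$$
\end{theorem}

We begin with an algebraic lemma. Let $R=\Q_\ell[[s_1,s_2]]$, and let $\sigma$ be the automorphism of $R$ given by $s_i\mapsto qs_i$.

\begin{lemma}\label{cone}
Let $C$ be a perfect complex of $R$-modules with $\sigma^*C\cong C$. Suppose that $C\otimes^L_RR/(s_i)$ has finite-dimensional cohomology for $i=1,2$. Then
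$$\chi\big(C\otimes^L_RR/(s_1)\big)=\chi\big(C\otimes^L_RR/(s_2)\big).$$
\end{lemma}
\begin{proof}
By Nakayama's lemma, $C$ is acyclic at the primes $(s_1)$ and $(s_2)$. So its cohomology is torsion, and its support contains only finitely many primes $\mathfrak p$ of height one. Let $n_{\mathfrak p}=\sum_j(-1)^j\length H^j(C)_{\mathfrak p}$. Filter the modules $H^j(C)$ so that the quotients have the form $R/\mathfrak p$ or $\Q_\ell$. The quotients $\Q_\ell$ contribute zero to the Euler characteristic, so that
$$\chi\big(C\otimes^L_RR/(s_i)\big)=\sum_{\mathfrak p}n_{\mathfrak p}\dim R/(\mathfrak p,s_i).$$

Each $\mathfrak p$ is stable under some power $\sigma^r$, $r>0$. This automorphism acts on forms of degree $d$ by $q^{rd}$, and these eigenvalues are distinct. Working modulo powers of the maximal ideal, and using that $\mathfrak p$ is closed, we see that $\mathfrak p$ contains the homogeneous components of its elements. Write $\mathfrak p=(g)$. The leading form of $g$ is then a multiple of $g$ of the same order, and so also generates $\mathfrak p$. Thus we may take $g$ to be homogeneous. It is divisible by neither $s_1$ nor $s_2$, and hence $\dim R/(g,s_i)=\deg g$ for both values of $i$.
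\end{proof}

\begin{proof}[Proof of Theorem~\ref{identity}]
Let $A=\cO^{\rm sh}_{X,x}$ and $U=\Spec A[1/\varpi h]$. The $\ell$-power roots of $\varpi$ and $h$ define a torsor on $U$ under $G=\Z_\ell(1)^2$, and hence a local system $\mathcal T$ of rank one over $\Z_\ell[[G]]$. The scheme $U$ has finite $\ell$-cohomological dimension, and the groups $H^i(U;\Z/\ell)$ are finite \cite[Th.\ finitude, 1.1]{SGA45}. If $\mathfrak n$ is the maximal ideal of $\Z_\ell[[G]]$, the complexes $R\Gamma(U;\mathcal T/\mathfrak n^j)$ are therefore perfect and compatible with reduction. Their derived limit is a perfect complex over $\Z_\ell[[G]]$. Let $C$ be its base change to $R$, where the two generators of $G$ are sent to $e^{s_1}$ and $e^{s_2}$. Then
$$H^i\big(C\otimes^L_RR/(s_2)\big)=H^i(U;\cL(\varpi)),\qquad H^i\big(C\otimes^L_RR/(s_1)\big)=H^i(U;\cL(h)).$$

Since $x$ is rational, Frobenius acts on $A$, fixing $\varpi$ and $h$. It raises the $\ell$-power roots of unity to the $q$-th power, so a lift of it to the torsor acts on $G$ as multiplication by $q$. It follows that $\sigma^*C\cong C$. We now compute the two specializations of $C$.

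First, $U_{\Kb}=M(X)\setminus M(H)$. Both $X$ and $H$ are regular at $x$, and $I$ acts trivially on $\Q_\ell(1)$. The Gysin sequence thus gives $\chi^u(U_{\Kb})=\chi^u(M(X))-\chi^u(M(H))$. By Lemma~\ref{log}, the groups $H^i(U;\cL(\varpi))$ are finite-dimensional and
\begin{equation}\label{first}
\chi(U;\cL(\varpi))=\chi^u(M(H))-\chi^u(M(X)).
\end{equation}

Next, the sheaves $\cL_j(h)$ are lisse on $W=\Spec A[1/h]$. The complement of $U$ in $W$ is $D=\Spec(A/\varpi)[1/h]$, which is regular because $Y$ is smooth away from $x$. So there is a Gysin sequence
$$\cdots\to H^{i-2}(D;\cL(h))(-1)\to H^i(W;\cL(h))\to H^i(U;\cL(h))\to\cdots.$$
By purity for the regular divisor $H$, the roots of $h$ induce isomorphisms $H^i(\Z_\ell(1);\Q_\ell)\cong H^i(W;\Q_\ell)$. By induction on $j$, the same holds with coefficients in $\cL_j(h)$. Hence $H^i(W;\cL(h))$ is the cohomology of the two-term complex $e^s-1\colon\Q_\ell[[s]]\to\Q_\ell[[s]]$, and $\chi(W;\cL(h))=-1$. Lemma~\ref{log}, applied to the morphism $h\colon Y\to\A^1_\F$ over the strict henselization of the origin, gives $\chi(D;\cL(h))=-\chi^u(M(h|_Y))$. Thus the groups $H^i(U;\cL(h))$ are finite-dimensional and
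\begin{equation}\label{second}
\chi(U;\cL(h))=\chi^u(M(h|_Y))-1.
\end{equation}
By Lemma~\ref{cone}, the numbers \eqref{first} and \eqref{second} are equal.
\end{proof}

\subsection{Passage to equal characteristic}\label{ss2.2}
The right hand side in Theorem~\ref{identity} involves only the special fiber. This has the following consequence.

\begin{corollary}\label{independent}
Let $X_1$ and $X_2$ satisfy Assumption~\ref{ass2} over two local fields with the same residue field, possibly of different characteristics. If their special fibers are isomorphic near $x$, then $\chi^u(M(X_1))=\chi^u(M(X_2))$.
\end{corollary}
\begin{proof}
We use induction on $n$. If $n=0$, then $M(X_i)$ is a finite set on which inertia acts transitively, and $\chi^u=1$. If $n\ge1$, choose a function $h$ on the common special fiber $Y$ as in Lemma~\ref{bertini}(i), and lift it to each $X_i$. The lifts lie in $\m_x\setminus\m_x^2$. Their zero schemes $H_i$ satisfy Assumption~\ref{ass2} near $x$, with relative dimension $n-1$ and with the same special fiber. Now apply Theorem~\ref{identity}.
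\end{proof}

\begin{proposition}\label{reduction}
Let $X$ be a regular model with isolated singularities and let $x$ be a singular point of $Y$. After a finite extension of $\F$, there exist a smooth $\F$-variety $P$ of dimension $n+1$ and a function $f$ on $P$, with an isolated critical point at $x$, such that $Y\cong\{f=0\}$ near $x$ and
$$\dim\Phi(f)=\dim\Phi(X),\qquad\dim\Phi(f)^u=\dim\Phi(X)^u.$$
\end{proposition}
\begin{proof}
Since $X$ is regular, $Y$ has embedding dimension $n+1$ at $x$. So near $x$ we can write $X=\{F=0\}$ in a smooth $\cO$-scheme $\mathcal P$ of relative dimension $n+1$. Let $P$ be the special fiber of $\mathcal P$ and let $f=F|_P$. By Lemma~\ref{bertini}(ii), after multiplying $F$ by a unit and shrinking $\mathcal P$, we may assume that $x$ is the only critical point of $f$.

The nonsmooth locus of $F\colon\mathcal P\to\Spec\cO[T]$ is then quasi-finite near $x$. It does not meet the fiber over the generic point of $\{\varpi=0\}$, by the choice of $f$. It does not meet the fiber over the generic point of $\{T=0\}$, because $X_K$ is smooth. The first equality now follows from Corollary~\ref{samerank}. The second follows from Corollary~\ref{independent} and Theorem~\ref{standard}(i).
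\end{proof}

\begin{proposition}\label{inequality}
Let $f$ be a function on a smooth $\F$-variety $P$ of dimension $n+1\ge2$, with $f(x)=0$ and with an isolated critical point at $x$. Let $H$ be any smooth hypersurface through $x$ such that $f|_H$ has an isolated critical point at $x$. Then
$$\dim\Phi(f)^u+\dim\Phi(f|_H)^u\le\dim\Phi(f|_H).$$
\end{proposition}
\begin{proof}
We work near $x$. Let $Y=\{f=0\}$. The intersection $Y\cap H$ is transverse away from $x$. By Lemma~\ref{bertini}(ii), we can choose an equation $h$ of $H$ such that $h|_Y$ is smooth away from $x$. By Theorem~\ref{standard}(i), the reduced cohomology of $M(f)$ lies in degree $n$, and that of $M(f|_H)$ and $M(h|_Y)$ lies in degree $n-1$. So Theorem~\ref{identity} reads
$$\dim\Phi(f)^u+\dim\Phi(f|_H)^u=\dim\Phi(h|_Y)^u.$$
The critical locus of $(f,h)\colon P\to\A^2$ meets each of $Y$ and $H$ only at $x$. Corollary~\ref{samerank}, applied to the two coordinate axes, gives $\dim\Phi(h|_Y)=\dim\Phi(f|_H)$.
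\end{proof}

\subsection{Adding squares}\label{ss2.3}
In this subsection $p$ is odd. We work over $\Fb$. Any finite collection of data is defined over a finite field, so Proposition~\ref{inequality} remains available. The phrase ``for almost all $a$'' means for all but finitely many $a\in\Fb$.

\begin{proposition}\label{squares}
Let $f$ be a function on a smooth variety $P$ of dimension $n+1\ge2$, with $f(x)=0$ and with an isolated critical point at $x$. Suppose that $\Phi(f)$ is unipotent. Let $y_1,\dots,y_n,z$ be local coordinates centered at $x$, and set $f_a=f+az^2$. Then, for almost all $a$, we have $\mu(f_a)=\mu(f)$ and $\Phi(f_a)$ is unipotent.
\end{proposition}

Set $b=\dim\Phi(f)$. A unipotent representation is tame, so $\mu(f)=b$ by Theorem~\ref{standard}(ii). Let $Z$ be the critical scheme of
$$\varphi\colon P\times\A^1\to S=\A^2,\qquad\varphi(v,a)=(f_a(v),a),$$
and denote the coordinates on $S$ by $(t,a)$. The scheme $Z$ is cut out by $n+1$ equations and contains the line $\{x\}\times\A^1$. If $\mu(f_a)<\infty$, the strict localization of $Z$ at $(x,a)$ is thus finite and flat of degree $\mu(f_a)$ over that of the $a$-line. So $\mu(f_a)$ is at least the Milnor number $\mu_{\rm gen}$ of the generic member of the family, with equality exactly when $Z$ is supported on $\{x\}\times\A^1$ near $(x,a)$. Equality holds for almost all $a$. In particular
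\begin{equation}\label{semicont}
\mu(f_a)=\mu_{\rm gen}\le\mu(f)=b\quad\text{for almost all }a.
\end{equation}
We prove Proposition~\ref{squares} by means of three claims.

\begin{claim}\label{claim1}
For almost all $a$, there are a function $g(y)$ and a smooth hypersurface $H$ through $x$, defined in \'etale neighborhoods, such that $f|_H\cong g$ and $f_a\cong g+w^2$.
\end{claim}

\begin{claim}\label{claim2}
For almost all $a$, $\dim\Phi(f_a)=\mu(f_a)=b$.
\end{claim}

\begin{claim}\label{claim3}
For almost all $a$, $\Phi(f_a)$ is tame and is isomorphic to $\Phi(f)$ as a representation of tame inertia.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim1}]
Let $c$ be the coefficient of $z^2$ in $f$, and assume that $a(a+c)\ne0$. Since $p$ is odd, Hensel's lemma gives a function $\psi(y)$ with $\psi(0)=0$ and $(\partial f/\partial z)(y,\psi)=-2a\psi$. We can then write
$$f(y,\psi+w)=f(y,\psi)-2a\psi w+w^2\rho(y,w),\qquad\rho(0,0)=c.$$
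Put $g=f(y,\psi)+a\psi^2$. Then $f_a(y,\psi+w)=g+w^2(\rho+a)$. The unit $\rho+a$ has a square root, so $f_a\cong g+w^2$. On the other hand,
$$f(y,\psi+\psi v)-g=\psi^2\big(v^2\rho(y,\psi v)-2av-a\big).$$
At $y=0$ the last factor is $cv^2-2av-a$, which has a simple root because $a(a+c)\ne0$. By Hensel's lemma this factor vanishes identically for some function $v(y)$. Take $H=\{z=\psi(1+v)\}$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim2}]
By Claim~\ref{claim1} and \eqref{semicont}, $\mu(g)=\mu(f_a)$ is finite. Proposition~\ref{inequality} and Theorem~\ref{standard}(ii) now give
$$b=\dim\Phi(f)^u\le\dim\Phi(g)\le\mu(g)=\mu(f_a)\le b.$$
So equality holds throughout, and $\Sw\Phi(g)=0$. By Theorem~\ref{standard}(iii), $\dim\Phi(f_a)=\dim\Phi(g)=b$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim3}]
By Claim~\ref{claim2}, $\mu_{\rm gen}=b$. Let $a$ be either $0$ or a value as in that claim. Near $(x,a)$, the morphism $\varphi$ is then smooth outside $\{x\}\times\A^1$, and this line maps isomorphically to $\{t=0\}$. We apply Theorem~\ref{generalbase}, with coefficients $\Lambda=\Z/\ell^j$. The sheaf $\mathcal V_a=\mathcal H^n(\Psi_{(x,a)})$ is a local system on $S_{(0,a)}\setminus\{t=0\}$. Its restriction to the line on which $a$ is constant gives the vanishing cycles of $f_a$. In particular, it is free of rank $b$.

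Let $\xi$ be a geometric generic point of $\{t=0\}$, and let $\eta$ be a geometric generic point of $S_{(\xi)}$. Let $V$ be the module of vanishing cycles at $x$ of the generic member of the family, over an algebraic closure of $\F(a)$. It is a representation of the inertia group $I_\xi$ of $S$ at $\xi$, since a purely inseparable extension of the constant field does not change this group. The triangle gives an $I_\xi$-equivariant exact sequence
$$H^n(\Psi_{(x,a),\xi})\to(\mathcal V_a)_\eta\to V\to H^{n+1}(\Psi_{(x,a),\xi}).$$
By base change, the outer terms are nearby cycles of the family of $n$-dimensional hypersurfaces $\{f_a=0\}$ over the $a$-line. The last term is zero, because the corresponding Milnor fiber is a limit of affine varieties of dimension $n$. The first term is zero for almost all $a$, by generic local acyclicity \cite[Th.\ finitude, 2.13]{SGA45}. Hence $V$ is free of rank $b$. The surjection $(\mathcal V_a)_\eta\to V$ is therefore an isomorphism for all the values of $a$ under consideration, including $a=0$.

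Since the rank of $V$ equals $\mu_{\rm gen}$, Theorem~\ref{standard}(ii) shows that $V$ is tame. Thus each $\mathcal V_a$ is tamely ramified along $\{t=0\}$. By Abhyankar's lemma, its monodromy factors through the Galois group of the tower of roots of $t$ of order prime to $p$. This group is the tame quotient both of $I_\xi$ and of the inertia group acting on the vanishing cycles of $f_a$. Letting $j\to\infty$, we find that $\Phi(f)$ and $\Phi(f_a)$ are both isomorphic to the $\ell$-adic representation defined by $V$.
\end{proof}

This proves Proposition~\ref{squares}.

\begin{proof}[Proof of Theorem~\ref{mainlocal}]
Suppose that $\Phi_x$ is unipotent, and let $f$ be as in Proposition~\ref{reduction}. Then $\Phi(f)$ is unipotent. Choose local coordinates $z_0,\dots,z_n$, and apply Proposition~\ref{squares} to each of them in turn. We obtain $a_0,\dots,a_n$ such that
$$\mu(f+a_0z_0^2+\cdots+a_nz_n^2)=\mu(f),$$
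and at each step only finitely many values of $a_i$ are excluded. Consider the Hessian matrix of this function at $x$. Its leading principal minor of size $i+1$ has degree at most one in $a_i$, and the coefficient of $a_i$ is twice the preceding minor. We can therefore choose the $a_i$ so that all of these minors are nonzero. The resulting function has a nondegenerate critical point. Hence $\mu(f)=1$, and $x$ is an ordinary double point of $Y$.

Finally, by Theorem~\ref{standard}(iv), the vanishing cycles at an ordinary double point of a regular model are unipotent exactly when $n$ is odd.
\end{proof}

\section{The global setting}\label{s3}

\subsection{Monodromy and weights}\label{ss3.1}
Throughout this section, $p$ is odd. Let $X$ be a proper flat local complete intersection over $\cO$, smooth outside a finite set $\Sigma\subseteq Y$. The vanishing cycle sequence contains the terms
\begin{equation}\label{vanseq}
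H^n(Y_{\Fb})\to H^n(X_{\Kb})\to\bigoplus_{x\in\Sigma}\Phi_x\to H^{n+1}(Y_{\Fb}).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{mainglobal}]
Inertia acts trivially on the outer terms of \eqref{vanseq}. So it acts unipotently on $H^n(X_{\Kb})$ $\iff$ it acts unipotently on every $\Phi_x$. Now apply Theorem~\ref{mainlocal}, together with the fact that a smooth proper model has unramified cohomology.
\end{proof}

We turn to odd dimensions. The next statements do not require regularity.

\begin{assumption}\label{ass3}
The scheme $X$ is flat and projective over $\cO$, of pure relative dimension $n=2k+1\ge3$, with smooth generic fiber. The singular locus $\Sigma$ of $Y$ consists of ordinary double points. We let $\tY$ be the blowup of $Y$ along $\Sigma$, with exceptional divisor $E$, and set $Y^\circ=Y\setminus\Sigma$.
\end{assumption}

The variety $\tY$ is smooth. The divisor $E$ is a disjoint union of smooth quadrics, and so has no cohomology in odd degrees. Weights on $H^n(X_{\Kb})$ refer to the eigenvalues of a lift of geometric Frobenius.

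\begin{lemma}\label{weights}
Under Assumption~\ref{ass3}, $b_n(\tY)\le b_n(X_K)$. Equality holds $\iff$ $H^n(X_{\Kb})$ is pure of weight $n$.
\end{lemma}
\begin{proof}
By Theorem~\ref{standard}(i) and (iv), the first map in \eqref{vanseq} is injective and its cokernel has weight $n+1$. Since $H^n(Y_{\Fb})=H^n_c(Y^\circ_{\Fb})$, there is also an exact sequence
$$H^{n-1}(E_{\Fb})\to H^n(Y_{\Fb})\to H^n(\tY_{\Fb})\to0.$$
The first term has weight $n-1$, and $H^n(\tY_{\Fb})$ has weight $n$ \cite{De}. So the part of weight $n$ of $H^n(X_{\Kb})$ has dimension $b_n(\tY)$.
\end{proof}

\subsection{Complete intersections}\label{ss3.2}
Let $X\subseteq\PP^N_\cO$ be a flat complete intersection defined by forms $F_1,\dots,F_c$ of degrees $d_1,\dots,d_c$, and let $f_i$ be the reduction of $F_i$. After eliminating linear equations, and discarding the trivial case of a linear space, we may assume that $c\ge1$ and that all $d_i\ge2$.

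\begin{lemma}\label{isolated}
If $X$ is regular, then $Y$ has only finitely many singular points.
\end{lemma}
\begin{proof}
Suppose that the singular locus of $Y_{\Fb}$ contains an integral projective curve $B$. By regularity, the Jacobian matrix of the $f_i$ has rank exactly $c-1$ along $B$. Thus
$$\mathcal M=\Ker\Big(\bigoplus_i\cO_B(-d_i)\to\Omega^1_{\PP^N}|_B\Big)$$
is a line bundle, and it has negative degree. Let $y$ be a vector representing a point of $B$, and let $(\lambda_i)\ne0$ satisfy $\sum\lambda_i\,df_i(y)=0$. Choose lifts $\tilde y$ and $\tilde\lambda_i$ to $\cO^{\rm sh}/\varpi^2$. Regularity of $X$ at this point means that
\begin{equation}\label{regcond}
\sum_i\tilde\lambda_iF_i(\tilde y)\not\equiv0\pmod{\varpi^2}.
\end{equation}

If $p\in\varpi^2\cO$, then $\cO/\varpi^2\cong\F[\varpi]/(\varpi^2)$, and we can write $F_i\equiv f_i+\varpi g_i$. By \eqref{regcond}, the expression $\sum\lambda_ig_i(y)$ defines a nowhere vanishing map $\mathcal M\to\cO_B$.

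Otherwise $\cO/\varpi^2=W_2(\F)$, and we use Teichm\"uller lifts. In Witt coordinates, $F_i([y])=(f_i(y),g_i(y))$, where $g_i$ is a form of degree $pd_i$. Since $f_i(y)=0$, the sum in \eqref{regcond} is $(0,\sum\lambda_i^pg_i(y))$. This defines a nowhere vanishing map $\mathcal M^{\otimes p}\to\cO_B$. In both cases we contradict $\deg\mathcal M<0$.
\end{proof}

\begin{lemma}\label{cidrop}
Suppose that the complete intersection $X$ satisfies Assumption~\ref{ass3}, that $\Sigma\ne\emptyset$, and that $X_K$ is not a quadric. Then $b_n(\tY)<b_n(X_K)$.
\end{lemma}
\begin{proof}
The number $b=b_n(X_K)$ depends only on $n$ and the degrees, and it is nonzero because $X_K$ is neither a linear space nor a quadric \cite[XI]{SGA7}. Choose affine coordinates centered at a point $x\in\Sigma$, and a nonzero relation $\sum\lambda_i\,df_i(x)=0$. Let $W=W(\F)$, and lift each $\lambda_i$ to a nonzero element $\tilde\lambda_i$ of $W$. Consider the tuples $(G_i)$ of forms over $W$ of degrees $d_i$ such that
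$$G_i(0)=0\quad\text{for all }i,\qquad\sum_i\tilde\lambda_i\,dG_i(0)=0.$$
Some $\tilde\lambda_i$ is a unit, so these tuples form a direct summand $\mathcal G$ of the module of all tuples, and $(f_i)$ lifts to $\mathcal G$. The lifts are Zariski dense in $\mathcal G[1/p]$. Since $d_i\ge2$, the elements of $\mathcal G$ generate $\bigoplus\cO(d_i)$ away from the origin. By Bertini's theorem in characteristic zero, we can thus choose a lift for which the generic fiber $Y_1$ of $X_1=\{G_1=\dots=G_c=0\}$ is smooth away from the origin. As $\tilde\lambda_c\ne0$, we can also arrange that $G_1,\dots,G_{c-1}$ define a smooth variety $T$ over $W[1/p]$.

Near the zero section, $X_1$ is a hypersurface in a smooth $W$-scheme. Its equation $\sum\tilde\lambda_iG_i$ vanishes to order two along the section, with nondegenerate quadratic part. The blowup of $X_1$ along the section therefore satisfies Assumption~\ref{ass3}. Its special fiber is the blowup of $Y$ at $x$, and its generic fiber is the blowup $\tY_1$ of $Y_1$ at its node. By Lemma~\ref{weights}, $b_n(\tY)\le b_n(\tY_1)$.

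Now embed $W[1/p]$ in $\C$. The one-nodal hypersurface section $Y_1$ of $T$ lies in a Lefschetz pencil. The vanishing cycles of the pencil are conjugate up to sign, and they span the middle cohomology of a smooth member because $H^n(T)=0$ \cite[Chapters 2 and 3]{Vo}. As $b\ne0$, they are all nonzero. Hence $b_n(\tY_1)\le b_n(Y_1)=b-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainci}]
Suppose that $H^n(X_{\Kb})$ is unramified but that $X$ is not smooth. By Lemma~\ref{isolated} and Corollary~\ref{mainglobal}, $n$ is odd and Assumption~\ref{ass3} holds. By Lemmas~\ref{cidrop} and~\ref{weights}, $H^n(X_{\Kb})$ is not pure of weight $n$. However, the weight-monodromy conjecture holds for smooth complete intersections over a local field, by Deligne \cite{De} and Scholze \cite[Theorem 9.6]{Sch}. For an unramified representation it asserts precisely this purity, a contradiction. The converse follows from smooth and proper base change.
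\end{proof}

\subsection{Calabi--Yau varieties}\label{ss3.3}
In general, we cannot deform $Y$ to a nodal variety in characteristic zero as we did above. We use the volume form instead. Let $K$ be a finite extension of $\Q_p$, with valuation $v$ normalized by $v(p)=1$.

\begin{proposition}\label{period}
Suppose that Assumption~\ref{ass3} holds and that $p>k$. Let $x\in\Sigma$ have local equation $Q=t$ with $v(t)>1/(p-k)$, and suppose that some $\omega\in H^0(X;\omega_{X/\cO})$ does not vanish at $x$. Then $b_n(\tY)<b_n(X_K)$. Consequently $H^n(X_{\Kb})$ is not pure of weight $n$, and $X_K$ does not have potentially good reduction.
\end{proposition}

After an unramified extension, we may assume that $Q=\sum_{i=0}^ky_iz_i$. The tube of $x$ in the rigid analytic space $X_K^{\rm an}$ is then
$$\mathcal U=\{Q=t,\ |y_i|<1,\ |z_i|<1\}.$$

\begin{claim}\label{notexact}
The class of $\omega$ in $H^n_{\rm dR}(\mathcal U)$ is nonzero.
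\end{claim}
\begin{proof}
Let $\omega_0=dy_0\wedge dz_0\wedge\dots\wedge dy_k\wedge dz_k/dQ$. This form generates the dualizing module at $x$, so $\omega=g\omega_0$ with $g$ a unit of $\cO[[y,z]]$. For multi-indices $\alpha,\beta$, define
$$\lambda(y^\alpha z^\beta)=0\quad\text{if }\alpha\ne\beta,\qquad\lambda(y^\alpha z^\alpha)=\frac{k!\,\alpha!}{(|\alpha|+k)!}\,t^{|\alpha|}.$$
If $t$ were a positive real number, $\lambda$ would be the average over the sphere $\{z=\bar y,\ \sum|y_i|^2=t\}$. Hence, for every polynomial $\phi$ and every linear vector field $\theta\in\mathfrak{so}(Q)$,
\begin{equation}\label{invariance}
\lambda((Q-t)\phi)=0,\qquad\lambda(\theta\phi)=0.
\end{equation}
These are polynomial identities in $t$ over $\Q$, so they also hold over $K$.

Let $j=|\alpha|$. If $j+k<p$, then $v((j+k)!)=0$. If $j\ge p-k$, then
$$v((j+k)!)\le\frac{j+k-1}{p-1}\le\frac{j}{p-k}.$$
In either case $v(\lambda(y^\alpha z^\alpha))\ge\varepsilon j$, where $\varepsilon=v(t)-1/(p-k)>0$. So $\lambda$ extends continuously to the analytic functions on the open unit polydisc, and \eqref{invariance} holds for all such functions $\phi$. The same estimate shows that $v(\lambda(g)-g(0))>0$. Thus $\lambda(g)\ne0$.

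The space $\mathcal U$ is a smooth closed subspace of the open polydisc, and both are quasi-Stein. So the de Rham cohomology of $\mathcal U$ is computed by global forms, and functions on $\mathcal U$ lift to the polydisc, uniquely up to multiples of $Q-t$. A basis $\theta_1,\theta_2,\dots$ of $\mathfrak{so}(Q)$ generates the tangent sheaf of $\mathcal U$ and preserves $\omega_0$. Every $(n-1)$-form on $\mathcal U$ can therefore be written as $\sum_i\phi_i\,\iota_{\theta_i}\omega_0$, and its differential is $(\sum_i\theta_i\phi_i)\omega_0$. By \eqref{invariance}, if $g\omega_0$ were exact we would have $\lambda(g)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{period}]
We use rigid cohomology with coefficients in $K$ \cite{Be1}, \cite{LS}. The formal completion of $X$ is proper, and it is smooth along $Y^\circ$, so it may be used to compute the rigid cohomology of $Y^\circ$. By the definition of cohomology with compact supports, there is an exact sequence
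$$H^n_{{\rm rig},c}(Y^\circ)\to H^n_{\rm dR}(X_K)\to H^n_{\rm dR}(\,]\Sigma[\,),$$
where $]\Sigma[$ is the union of the tubes of the singular points. Moreover, the natural map $H^n_{{\rm rig},c}(Y^\circ)\to H^n_{\rm rig}(Y^\circ)$ factors through $H^n_{\rm dR}(X_K)$. By Claim~\ref{notexact}, its rank is less than $b_n(X_K)$.

The same map also factors as
$$H^n_{{\rm rig},c}(Y^\circ)\to H^n_{\rm rig}(\tY)\to H^n_{\rm rig}(Y^\circ).$$
Since $H^n_{\rm rig}(E)=H^{n-2}_{\rm rig}(E)=0$, the excision and Gysin sequences \cite{Be2} show that the first arrow is surjective and the second is injective. The rank is therefore $\dim H^n_{\rm rig}(\tY)$. For the smooth projective variety $\tY$, this is the crystalline Betti number \cite{Be2}, which equals $b_n(\tY)$ by Katz--Messing \cite{KM}. Hence $b_n(\tY)<b_n(X_K)$. The remaining assertions follow from Lemma~\ref{weights} and the purity of the cohomology of a smooth proper model.
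\end{proof}

\begin{proof}[Proof of Theorem~\ref{maincy}]
If $X$ is smooth, its cohomology is unramified and pure. Conversely, suppose that $H^n(X_{\Kb})$ is unramified and that $Y$ has a singular point $x$. The prime $p$ is odd, since $p>e+k\ge2$. By Corollary~\ref{mainglobal}, Assumption~\ref{ass3} holds. As $X$ is regular, the parameter $t$ at $x$ is a uniformizer, and $v(t)=1/e>1/(p-k)$. By Proposition~\ref{period}, $H^n(X_{\Kb})$ is not pure of weight $n$.
\end{proof}

\begin{remark}
In the situation of Proposition~\ref{period}, Poincar\'e duality and the proof of Lemma~\ref{weights} show that the weight $n+1$ occurs in $H^n(X_{\Kb})$. Thus the middle map of \eqref{vanseq} is nonzero, that is, some vanishing cycle is nonzero. If $\Sigma$ is a single point, the Picard--Lefschetz formula \cite[XV]{SGA7} then shows that $H^n(X_{\Kb})$ is ramified, so the purity condition in Theorem~\ref{maincy} can be omitted. When there are several nodes, we cannot exclude cancellation between their contributions to that formula without appealing to the weight-monodromy conjecture.
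\end{remark}

\end{document}
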